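\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cN{\mathcal N}
\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\xX{\mathscr X}
\def\vep{\varepsilon}\def\La{\Lambda}\def\la{\lambda}\def\si{\sigma}

\title{Essential hyperbolicity of four-dimensional singular flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a $C^1$ generic vector field on a closed $4$-manifold that is away from homoclinic tangencies and heterodimensional cycles. We prove that each of its Lyapunov stable chain recurrence classes is a sink or a singular hyperbolic attractor, and that their basins fill an open and dense set. In particular, the heterodimensional cycles in the derived-from-Lorenz example of Li, Yang, Yang and Zheng cannot be avoided. In arbitrary dimension we obtain singular hyperbolicity for the Lyapunov stable classes that have no singularity, or whose singularities have a one-dimensional unstable or a two-dimensional stable manifold.
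\end{abstract}

\section{Introduction}

\subsection{Motivation}

Palis \cite{Pa} conjectured that homoclinic tangencies and heterodimensional cycles account for every robust failure of hyperbolicity. For $C^1$ surface diffeomorphisms this is a theorem of Pujals and Sambarino \cite{PS}. In higher dimensions Crovisier and Pujals \cite{CP} proved it for the attracting part of the dynamics: a generic diffeomorphism away from both bifurcations has hyperbolic attractors whose basins are open and dense. They call this \emph{essential hyperbolicity}. A proof of the whole conjecture for diffeomorphisms has recently been announced \cite{YY}. We do not use it.

For flows the Lorenz attractor forces one to replace hyperbolicity by singular hyperbolicity \cite{MPP}. In dimension three the resulting conjecture was proved by Crovisier and Yang \cite{CY1}, after \cite{ARH,BGY,GY}. Much less is known from dimension four on. Gan, Yang and Zheng \cite{GYZ} showed that, generically away from tangencies, a nontrivial Lyapunov stable class is a homoclinic class and its singularities are Lorenz-like. Li, Yang, Yang and Zheng \cite{LYYZ} then showed that such a class need not be singular hyperbolic, already in dimension four. Further examples of attractors that are not sectionally expanding appear in \cite{ABMR}.

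The example of \cite{LYYZ} contains a robust heterodimensional cycle. The Palis conjecture predicts that this is the only way in which singular hyperbolicity can fail away from tangencies. We confirm the prediction for Lyapunov stable classes in dimension four.

\subsection{Precise statement of our results}

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $\xX^1(M)$ be the space of $C^1$ vector fields on $M$. Let $\cA\subset\xX^1(M)$ be the open set of fields that are not limits of fields with a homoclinic tangency or a heterodimensional cycle. Both bifurcations refer to hyperbolic periodic orbits only. Nothing is assumed about cycles through singularities.

A compact invariant set is \emph{singular hyperbolic} if the tangent flow has a dominated splitting $E^s\oplus F$ over it, where $E^s$ is uniformly contracted and the area of every $2$-plane in $F$ is uniformly expanded. Without singularities this is uniform hyperbolicity. An \emph{attractor} is a transitive attracting set. A chain recurrence class is \emph{nontrivial} if it is not a single singularity or periodic orbit.

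\begin{TheoremA}
Let $d=4$ and let $X$ be generic in $\cA$. Then every Lyapunov stable chain recurrence class of $X$ is a sink or a singular hyperbolic attractor. The union of their basins is open and dense in $M$.
\end{TheoremA}

This follows from a result that holds in every dimension.

\begin{TheoremB}
Let $X$ be generic in $\cA$ and let $C$ be a nontrivial Lyapunov stable chain recurrence class. Assume that $C$ contains no singularity, or that it contains a singularity $\si$ with $\dim W^u(\si)=1$ or $\dim W^s(\si)=2$. Then $C$ is a singular hyperbolic attractor.
\end{TheoremB}

The singularity in \cite{LYYZ} has a one-dimensional unstable manifold. So neither theorem holds if only tangencies are excluded.

\subsection{Idea of the proof}

We first show that the only exponent that can vanish on $C$ is the weakest stable one. To do so we steer an unstable manifold of the class, by many small pushes, into the stable manifold of a periodic orbit with a nearly vanishing exponent.

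If that exponent does vanish, we follow the dichotomy of \cite{CP}: either two points of $C$ lie on one strong stable leaf, or the weak direction behaves like an extremal bundle. Our treatment of both cases differs from theirs.

In the first case one wants to put both points on the unstable manifold of a periodic orbit, since this leads to a cycle. The difficulty is that connecting one point may disconnect the other. We order the points of the unstable manifold by age, and select an almost connected pair for which the past of one point leaves enough room to move the other.

In the second case one needs an analogue of Ma\~n\'e's theorem on one-dimensional maps \cite{Ma}. The known analogues \cite{PS,CP,CY1} first construct topologically stable manifolds; see also \cite{CY3}. We give an ergodic argument that needs neither these manifolds nor Markov boxes. It studies the distance from each point of a long orbit segment to its nearest neighbor in the weak direction.

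\subsection{Further discussions}

We do not treat classes of saddle type, for which the expected conclusion is multisingular hyperbolicity \cite{BdL}, and we do not address the finiteness of the number of attractors. For Lyapunov stable classes one case remains.

\begin{Question}
Does Theorem B hold when $d\ge5$ and $3\le\dim W^s(\si)\le d-2$?
\end{Question}

Only Proposition \ref{p.connection} is missing there. Its proof needs a lower bound for the size of unstable discs. In the remaining case these discs are cut by $W^u(\si)$, whose recurrence we cannot control.

Section \ref{s.prelim} collects known tools. Section \ref{s.key} states four propositions and derives the theorems from them. The propositions are proved in Sections \ref{s.weak}, \ref{s.connection} and \ref{s.contraction}.

\section{Preliminaries}\label{s.prelim}

\subsection{Rescaled charts}

Let $\phi_t$ be the flow of $X$. For a regular point $x$, let $\cN_x=X(x)^\perp$. Let $\psi_t$ be the linear Poincar\'e flow on $\cN$, and put
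\[\psi^*_t|_{\cN_x}=\frac{\|X(x)\|}{\|X(\phi_tx)\|}\,\psi_t|_{\cN_x}.\]
We identify a vector $v\in\cN_x$, in a small ball of fixed radius, with the point $\exp_x(\|X(x)\|v)$. These points form a section $\Sigma_x$. \emph{Distances between nearby regular orbits, and sizes of discs, are always measured in these charts.}

The charts are uniform in the following sense, due to Liao (see \cite{GY,CY1}). For bounded $t$ the holonomy $\Sigma_x\to\Sigma_{\phi_tx}$ is defined on a ball of uniform radius. Its derivative is $\psi_t^*$ at the origin and is uniformly bounded and equicontinuous. The transition time of $v$ is $t+O(|v|)$. For a smooth field the second derivatives are uniformly bounded. A perturbation that is $C^1$ small at the scale of the charts is $C^1$ small on $M$.

An ergodic measure $\mu$ is \emph{regular} if it is not supported on a singularity. Its exponents for $\psi_t$ and $\psi_t^*$ agree, and we denote them by $\la_1(\mu)\le\dots\le\la_{d-1}(\mu)$. We call $\mu$ \emph{$k$-neutral} if $\la_k(\mu)=0$. The \emph{index} of a hyperbolic periodic orbit, or of a hyperbolic regular measure, is the number of its negative exponents.

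\subsection{Perturbation lemmas}

The \emph{tube} of radius $r$ and length $T_0$ at $z$ is $\phi_{[0,T_0]}(B)$, where $B\subset\Sigma_z$ is the ball of radius $r$. It is \emph{embedded} if the flow is injective on $B\times[0,T_0]$.

\begin{Lemma}[Uniform connecting lemma \cite{Ha,WX,W02a}]\label{l.connect}
Given $X$ and $\vep>0$, there are $T_0,\rho>1$ with the following property, for all $Y$ near $X$ and all small $r$. Let $\Delta$ be an embedded tube of $Y$, of radius $r$ and length $T_0$, at $z$. Suppose that $x,y\notin\Delta$, and that the forward orbit of $x$ and the backward orbit of $y$ meet the ball of radius $r/\rho$ in $\Sigma_z$. Then an $\vep$-perturbation of $Y$ supported in $\Delta$ puts $y$ on the forward orbit of $x$. Outside $\Delta$, the new segment from $x$ to $y$ consists of pieces of the two given segments.
\end{Lemma}

The proof is local. It uses only bounds and a modulus of continuity for the derivatives of the holonomies along $\Delta$. Hence $Y$ needs to be near $X$ only on $\Delta$, and in rescaled charts no lower bound on $\|Y(z)\|$ is needed.

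Suppose that a periodic orbit has a one-dimensional bundle, with exponent $\chi$, in a uniformly dominated splitting. By Franks' lemma we can \emph{flip} the orbit, that is, reverse the sign of $\chi$ by a perturbation of size $O(|\chi|)$. The support can be an arbitrarily thin neighborhood of the orbit, and then compact parts of the strong invariant manifolds move arbitrarily little; compare \cite{Go}.

\subsection{Generic properties}\label{s.generic}

We use the following form of Baire's theorem.
\begin{enumerate}[(G1)]
\item If a generic field is a limit of fields with an open property, then it has the property.
\end{enumerate}
We apply it to countably many properties, expressed through continuations of critical elements. Continuations keep their names, and $C(p,Y)$ denotes the chain recurrence class of $p$ for $Y$. It depends upper semi-continuously on $Y$.

Let $X\in\cA$ be generic and let $C$ be a nontrivial Lyapunov stable class.
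\begin{enumerate}[(G1),start=2]
\item \cite{BC,ABCDW,MP} The critical elements are hyperbolic. The class of a periodic orbit $p$ is its homoclinic class, and so is transitive. It is Lyapunov stable if and only if it contains $W^u(p)$, and it then has arbitrarily small attracting neighborhoods. Its periodic orbits with exponents close to those of $p$ are dense in it. Since $X\in\cA$, all its periodic orbits have the same index and are homoclinically related.

\item \cite{GYZ} The class $C$ contains a periodic orbit $p_0$, whose index we denote by $i$. At each singularity $\si\in C$ there is a dominated splitting $E^{ss}_\si\oplus E^c_\si\oplus E^u_\si$, with $\dim E^{ss}_\si=i$ and $\dim E^c_\si=1$. The stable space is $E^{ss}_\si\oplus E^c_\si$, and the area of $2$-planes in $E^c_\si\oplus E^u_\si$ is expanded. The strong stable manifold $W^{ss}(\si)$ meets $C$ only at $\si$.

\item \cite{W02b,W04,Cr,ABC}; for flows see \cite{W96,GY,SGW,GYZ}. The hyperbolic splittings of the periodic orbits of fields near $X$ are uniformly dominated. If the $k$-th exponent of such an orbit is close to zero, the orbit has uniformly dominated splittings of indices $k-1$ and $k$. A hyperbolic regular ergodic measure is supported in the class of a periodic orbit of the same index. A $k$-neutral measure has no other zero exponent. Its support is the Hausdorff limit of periodic orbits of $X$ of index $k$, whose $k$-th exponent and $k$-th multiplier both tend to zero. (The last statement combines the ergodic closing lemma, Franks' lemma and (G1).)

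\item Let $p\subset C$ be periodic. If a component of $W^s(\si)\setminus W^{ss}(\si)$ meets $C$, then it meets $W^u(p)$ transversely. Each component of $W^u(p)\setminus p$ meets $W^s(p)$ transversely. Both facts follow from Lemma \ref{l.connect} and (G1). If $\dim W^u(\si)=1$, each unstable separatrix of $\si$ is dense in $C$ \cite{MP}.
\end{enumerate}

Let $\hat C$ be the subset of the projective tangent bundle formed by the flow directions at the regular points of $C$, and by all lines in $E^c_\si\oplus E^u_\si$ at its singularities. By (G3) and \cite{LGW}, it is compact and varies upper semi-continuously, and $\psi^*_t$ extends to it. By (G2)--(G4) it carries a dominated splitting
\[\cN=\cN^s\oplus\cN^u,\qquad \dim\cN^s=i.\]
For a measure on $\hat C$ lying over a singularity, the exponents of $\psi^*_t$ on $\cN^s$ are negative.

We write $\La_Y$ for the maximal invariant set of $Y$ in a small attracting neighborhood of $C$. It contains the unstable manifolds of its points. Dominated splittings and uniform estimates over $\hat C$ persist over $\La_Y$ for $Y$ near $X$ \cite{CLYZ}.

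\section{Key properties and proofs of the theorems}\label{s.key}

We keep $X$, $C$, $p_0$ and $i$ as in Section \ref{s.generic}. For a field near $X$, call a hyperbolic periodic orbit $p$ of index $i$ \emph{attached} if $W^u(p_0)$ meets $W^s(p)$ transversely.

\begin{Proposition}\label{p.index}
There is a neighborhood $\cU_0\subset\cA$ of $X$ such that for every $Y\in\cU_0$:
\begin{enumerate}[(a)]
\item $W^u(p_0)\subset C(p_0,Y)$;
\item if $p$ is attached and $q$ is a hyperbolic periodic orbit of index different from $i$, then $W^u(p)\cap W^s(q)=\emptyset$.
\end{enumerate}
\end{Proposition}

By (a), the class $C(p_0,Y)$ is Lyapunov stable for generic $Y\in\cU_0$. So everything we say about $C$ applies to it too.

\begin{Proposition}\label{p.weak}
Every regular ergodic measure on $C$ is hyperbolic of index $i$, or is $i$-neutral. If an $i$-neutral measure exists, then:
\begin{enumerate}[(a)]
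\item arbitrarily near $X$ there are fields with an attached orbit whose $i$-th exponent is arbitrarily close to zero;
\item over $\hat C$ there is a dominated splitting $\cN^s=\cN^{ss}\oplus\cN^c$, where $\dim\cN^c=1$ and $\psi^*_t$ contracts $\cN^{ss}$ uniformly.
\end{enumerate}
\end{Proposition}

In the situation of (b), the tangent flow has a dominated, uniformly contracted bundle $E^{ss}$ of dimension $i-1$, which projects to $\cN^{ss}$ \cite[Lemma 2.13]{GY}. Let $\cF(x)$ be the corresponding strong stable leaf of $x\in\La_Y$. A \emph{strong connection} is a pair $x\neq y$ with $y\in\cF(x)$. In a chart we write $y=(y^{ss},y^c,y^u)$ and use the maximum norm.

\begin{Lemma}[compare \cite{BC2}]\label{l.cone}
Let $A,B\subset\La_Y$ be compact invariant sets with no strong connection between them, and let $\alpha>0$. Then for every regular $x\in A$ and every $y\in B\cap\Sigma_x$ within a uniform distance of $x$,
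\begin{equation}\label{e.cone}
|y^{ss}|\le\alpha\max(|y^c|,|y^u|).
\end{equation}
Moreover, a limit of invariant sets that contain strong connections, for a convergent sequence of fields, contains a strong connection.
\end{Lemma}

\begin{proof}
If \eqref{e.cone} fails, the segment from $x$ to $y$ lies in a fixed cone about $E^{ss}$. Its backward iterates grow and become tangent to $E^{ss}$. Stop them when their Riemannian length reaches a small fixed value, and let $|y|\to0$. The limit is a strong connection. For the last assertion, iterate each connection until it has that fixed length.
\end{proof}

The same argument shows that if $C$ has no strong connection, then neither has $\La_Y$, for a smaller attracting neighborhood and all $Y$ near $X$. In that case \eqref{e.cone} holds on $\La_Y$ uniformly in $Y$.

\begin{Proposition}\label{p.connection}
Suppose that $C$ carries an $i$-neutral measure, and that every singularity in $C$ has a one-dimensional unstable manifold. Then arbitrarily near $X$ there are generic fields $X'$ such that $C(p_0,X')$ has no strong connection.
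\end{Proposition}

\begin{Proposition}\label{p.contraction}
If $C$ has the splitting of Proposition \ref{p.weak}(b) and has no strong connection, then $\psi^*_t$ contracts $\cN^s$ uniformly over $\hat C$.
\end{Proposition}

\begin{proof}[Proof of Theorem B]
Suppose that $\cN^s$ is not uniformly contracted over $\hat C$. Then some ergodic measure has a non-negative exponent on $\cN^s$, and by Proposition \ref{p.weak} it is $i$-neutral. By (G1), contraction also fails for the class of $p_0$ for every field near $X$.

If $\dim W^s(\si)=2$, then $i=1$, the leaves of $\cF$ are points, and there are no strong connections. In the other cases Proposition \ref{p.connection} gives a nearby generic field whose class has none. Either way Proposition \ref{p.contraction} gives a contradiction.

So $\cN^s$ is uniformly contracted. By \cite[Lemma 2.13]{GY} the tangent flow has a dominated splitting $E^s\oplus F$, with $E^s$ contracted and of dimension $i$. For every ergodic measure the two smallest exponents in $F$ have positive sum. This follows from Proposition \ref{p.weak} for regular measures and from (G3) for singular ones. Hence $F$ is sectionally expanded \cite{Ar}. Finally, a singular hyperbolic Lyapunov stable class of a generic field is an attractor \cite{PYY,CY2}.
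\end{proof}

\begin{proof}[Proof of Theorem A]
A trivial Lyapunov stable class is a sink. A nontrivial one has $i\in\{1,2\}$, so by (G3) its singularities have stable dimension $2$ or $3$, and Theorem B applies. For a generic field, the points whose $\omega$-limit set is a Lyapunov stable class form a residual set \cite{MP,BC}. Basins of attractors are open, and the theorem follows.
\end{proof}

\section{Weak exponents: proof of Propositions \ref{p.index} and \ref{p.weak}}\label{s.weak}

\subsection{Proof of Proposition \ref{p.index}}

The property $W^u(p_0)\not\subset C(p_0,Y)$ is open, so (a) follows from (G1). A similar use of Lyapunov stability appears in \cite{Po}.

For (b), suppose that $\gamma$ is an orbit in $W^u(p)\cap W^s(q)$. Take generic fields $Y_n\to Y$. The class $C(p_0,Y_n)$ is transitive and contains $W^u(p)$. Hence, given small neighborhoods $V_p$ and $V_q$, for large $n$ the field $Y_n$ has an orbit segment from $V_q$ to $V_p$ that meets them only at its ends. This segment avoids a small fixed ball $B$ centered on $\gamma$, because the orbits through $B$ come directly from $V_p$.

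When $V_p$ and $V_q$ are small, the segment passes close to fixed fundamental domains of $W^u(q)$ and of $W^s(p)$. These domains are disjoint from $\overline\gamma$. Two applications of Lemma \ref{l.connect}, in tubes disjoint from $\overline\gamma$, give an orbit from $q$ to $p$ that avoids $B$. A perturbation in $B$, whose size tends to zero as $n\to\infty$, restores $\gamma$. We get a heterodimensional cycle arbitrarily near $Y\in\cA$, a contradiction. \qed

\subsection{Reaching a weak periodic orbit}

Let $K\subset C$ be the support of a non-periodic regular ergodic measure. Let $O_n\to K$ be periodic orbits of $X$, of index at least $k$, with a uniformly dominated splitting $\cN=E\oplus F$, $\dim E=k$. Passing to a subsequence, their sets of directions converge to a set $\hat K\subset\hat C$.

\begin{Lemma}\label{l.pull}
Assume the following.
\begin{enumerate}[(i)]
\item Either $E$ is uniformly contracted over $\hat K$, or there is a uniformly dominated splitting $E=E'\oplus E''$ with $\dim E''=1$. In the second case, the multiplier of $O_n$ on $E''$ tends to zero, no invariant measure on $\hat K$ has a positive exponent on $E''$, and $k\le i$ if $K$ contains a singularity.
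\item Either $K$ carries a regular ergodic measure whose exponents on $F$ are positive, or $k=i$ and $K$ contains a singularity.
\end{enumerate}
Then for every $\vep>0$ and large $n$, there is an $\vep$-perturbation of $X$, supported off $p_0\cup O_n$, for which $W^u(p_0)$ meets $W^s(O_n)$.
\end{Lemma}

\begin{proof}
Write $O=O_n$. An \emph{$F$-disc} is a graph of small slope over a ball of $F$.

\emph{Step 1: an initial disc.} For arbitrarily small $r$ and large $n$, there is an $F$-disc in $C$ of radius $8r$ whose center is within $r$ of $O$.

In the first case of (ii), use the local unstable manifold of a typical point. If the measure is a periodic orbit $q$, use a point of $K\cap W^u(q)\setminus q$ instead. The center is then a fixed non-periodic point of $K$.

In the second case, $K$ meets a component of $W^s(\si)\setminus W^{ss}(\si)$, and by (G5) a disc of $W^u(p_0)$ crosses that component. Any two orbits in the component approach each other in the rescaled charts. So forward iterates of the disc give what we need, this time inside $W^u(p_0)$.

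If the disc meets $W^s(O)$, then $O\subset C$ and we are done by (G2). This happens when $E$ is uniformly contracted. From now on assume that it does not happen.

\emph{Step 2: constants.} Let $T_0,\rho$ be given by Lemma \ref{l.connect}, for the maximum norm of the splitting. Choose $T>T_0$ such that each domination has ratio at least $100$ in time $T$. Let $f$ denote the time-$T$ map and its holonomies, and put $J=\|\psi^*_T|_{E''}\|$. Let $L$ bound the factor by which small distances change in time at most $T$. Put $\kappa=1/(10\rho)$, and choose $n_1$ with $e^{-\kappa n_1/4}<1/(32L^2)$. By (i) and Birkhoff averaging, there is a continuous function $b$ such that
\begin{equation}\label{e.sub}
\log J+b\circ f-b\le\kappa/4\quad\text{near }\hat K .
\end{equation}

Let $Z$ consist of the singularities in $K$, the periodic orbits in $K$ of period at most $(n_1+2)T$, and $p_0$ if $p_0\subset K$. These are finitely many hyperbolic critical elements, and the exponents on $E''$ over them are negative. Fix a small isolating neighborhood $W$ of $Z$ in which products of $J$ decay exponentially. Then take a large integer $\ell$, and a neighborhood $W'$ of $Z$ so small that an orbit through $W'$ stays well inside $W$ for $\ell$ steps before and after. In the first case of (ii) we also keep the initial point outside $\overline{W'}$. The initial radius $r$ is chosen last.

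\emph{Step 3: a pseudo-orbit.} Suppose that we have an $F$-disc of radius $8r$, disjoint from $O$, whose center is within $r$ of a point $o\in O$. If some point of the concentric disc of radius $4r$ is within $r/2$ of $O$, we recenter there, change $o$, and halve $r$. After finitely many such changes we get data $D_t,o_t,r_t$ such that the inner disc of radius $4r_t$ is at distance more than $r_t/2$ from $O$.

Let $z^*\in D_t$ be the point with zero $F$-coordinate in the chart at $o_t$. Then $|z^*|\le(1+o(1))r_t$. If $o_t\notin W'$ we \emph{push}: we translate the disc by $-\kappa z^*$. In either case we then apply $f$. The new distance bound is $e^{-\kappa/2}J(o_t)r_t$ after a push, and $(1+o(1))J(o_t)r_t$ otherwise. By domination, the image of the disc of radius $r_t$ about $z^*$ contains a disc of eight times that radius. So the construction continues.

By \eqref{e.sub}, the quantity $R_t=r_te^{b(o_t)}$ is multiplied by at most $e^{-\kappa/4}$ at each push. It also decays exponentially during each visit to $W$. For large $\ell$ it follows that $r_t$ stays small and tends to zero.

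Fix a large time $m$. Choose $z_m\in D_m$ on the local stable manifold of $O$ tangent to $E$. Pulling it back through the construction gives a pseudo-orbit $z_0,\dots,z_m$, with $z_t$ in the inner disc of $D_t$. It jumps, by at most $r_t/(4\rho)$, at the times of the pushes. For each such $t$ let $\Delta_t$ be the tube of radius $r_t/4$ at $z_t$. It is disjoint from $p_0$ and at distance at least $r_t/(4L)$ from $O$.

\emph{Step 4: the tubes are not revisited.} Suppose that the piece of orbit, or the tube, of a later step $t'$ meets $\Delta_t$. Then $r_{t'}\ge r_t/(16L^2)$. Compare the values of $b$ at the meeting place; as a Birkhoff average, $b$ varies along one step by an amount bounded independently of the averaging time. After enlarging $L$ by this fixed amount, we get $R_{t'}\ge R_t/(32L^2)$.

If all the steps in between are pushes, then $t'-t\le n_1$. Letting the initial radius tend to zero gives a periodic orbit in $K\setminus Z$ of period at most $(n_1+2)T$, which is impossible. The same argument shows that each tube is embedded.

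Otherwise the pseudo-orbit enters $W'$ between $t$ and $t'$. It cannot stay in $W$ throughout, since $Z$ is the only chain recurrent set there. So each visit to $W$ that reaches $W'$ between $t$ and $t'$ contributes at least $\ell$ steps. For large $\ell$ this contradicts the bound on $R_{t'}$.

The true forward orbit of $z_m$ also avoids the tubes. Indeed, for late $t$ the radius $r_t$ is far below the distance between different strands of $O$, and the dynamics is essentially linear. When that orbit next passes the location of $\Delta_t$, its distance to $O$ is at most a constant times $r_t$ times the multiplier on $E''$. This is much less than $r_t$. The finitely many earlier tubes are avoided when $m$ is large.

\emph{Step 5: realization.} Apply Lemma \ref{l.connect} in the tubes, in order. If $z_t\in W^u(p_0)$ for the field obtained so far, the perturbation in $\Delta_t$ gives $z_{t+1}\in W^u(p_0)$. To start, either $z_0\in W^u(p_0)$, or step $0$ is a push and $z_0\in C$ is accumulated by $W^u(p_0)$. The tubes are disjoint, so the total perturbation has size at most $\vep$. At the end $z_m\in W^u(p_0)\cap W^s(O)$.
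\end{proof}

\subsection{Proof of Proposition \ref{p.weak}}

Hyperbolic regular measures on $C$ have index $i$, by (G2) and (G4).

Let $k$ be the least integer for which $C$ carries a $k$-neutral measure, and suppose that $k\le i$. No measure on $\hat C$ has a positive $k$-th exponent. So Lemma \ref{l.pull} applies to the support of a $k$-neutral measure and the orbits given by (G4). By Proposition \ref{p.index} we must have $k=i$. Making the intersection transverse proves (a).

For a generic field with an orbit as in (a), the periodic orbits with nearly vanishing $i$-th exponent are dense in the class. By (G4) the class has a splitting $\cN^s=\cN^{ss}\oplus\cN^c$. Over a singularity this is a splitting of $E^{ss}_\si$, so it is defined over all the lines in $E^c_\si\oplus E^u_\si$. The existence of this splitting is an open property, so $C$ has it by (G1). All exponents on $\cN^{ss}$ are negative, and (b) follows.

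Finally, suppose that $\mu$ is $k$-neutral with $k>i$, and let $K$ be its support. Assume first that $K$ contains a singularity, or carries a regular ergodic measure with $\la_{i+1}>0$. Apply Lemma \ref{l.pull}, with $E=\cN^s$, to the orbits of index $k$ given by (G4). Condition (i) holds by what we have just proved. The conclusion contradicts Proposition \ref{p.index}.

Otherwise every ergodic measure on $K$ is $k'$-neutral for some $k'>i$. Choose one with $k'$ least, and apply Lemma \ref{l.pull} to its support with $\dim E=k'$. This gives the same contradiction. \qed

\medskip
We record a consequence. The action of the tangent flow on the areas spanned by the flow direction and a vector of $\cN^u$ has positive exponents for every measure on $\hat C$. It is therefore uniformly expanding. In particular:
\begin{enumerate}[(E)]
\item For $Y$ near $X$, the flow $\psi_t$ expands $\cN^u$ exponentially along the orbit segments of $\La_Y$ whose ends lie outside a fixed neighborhood of the singularities.
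\end{enumerate}

\section{Strong connections: proof of Proposition \ref{p.connection}}\label{s.connection}

Let $\cU_1\subset\cU_0$ be a small neighborhood of $X$ in which the splitting, the contraction of $\cN^{ss}$, and (E) persist. By Proposition \ref{p.weak}(a) and (G2), there is a generic $X_1$, much closer to $X$, with two further periodic orbits $p$ and $p'$ in the class of $p_0$. Their center exponents lie in $(-\chi,0)$, where $\chi$ is so small that all the perturbations of size $O(\chi)$ made below stay in $\cU_1$. Choosing $p$ suitably in a horseshoe, we may assume that its center multiplier is positive. Let $\cU_2$ be a small neighborhood of $X_1$ in which these properties persist and $p_0,p,p'$ remain homoclinically related.

\subsection{Unfolded connections give cycles}

An \emph{unfolded connection} consists of a continuous family $Y_v\in\cU_2$ and of points $x_v,y_v\in W^u(p,Y_v)\setminus p$. Here $v$ runs over a closed ball of $\RR^{d-i}$, the fields coincide near $p$, and the points vary continuously in a compact part of $W^u(p)$. We require that $y_v$ cross the flow saturation of a compact piece of $\cF(x_v)$ with non-zero degree. This makes sense because that saturation has codimension $d-i$.

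The next lemma is in the spirit of \cite{BD,CP}. It assumes nothing about the forward orbits of $x_v$ and $y_v$.

\begin{Lemma}\label{l.unfold}
There is no unfolded connection.
\end{Lemma}

\begin{proof}
Suppose there is one. By the inclination lemma we may replace $y_v$ by a nearby continuous family in $W^u(p')$.

Make a perturbation of size $O(\chi)$, in a tiny neighborhood of $p$, that replaces $p$ by an annulus $S$ of periodic orbits $p(s)$, $s\in[-1,1]$. The annulus is tangent to the center direction and attracts in that direction from outside. The strong unstable manifolds of the orbits $p(s)$ form a band $W^u(S)$, transverse to $\cF$.

Replace $x_v$ by a nearby point on the strong unstable manifold of $p(0)$. As the neighborhood shrinks, these points and their leaves converge to the original ones. So the degree is still non-zero. We obtain a field $Y$ and a point $y\in W^u(p')$ such that $\cF(y)$ crosses the interior of the band. This crossing persists under small perturbations supported off $S$.

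We next make $y$ a limit of homoclinic points of $p'$. For generic $Y_n\to Y$, transitivity gives an orbit from near $y$ to near $p'$. Stop it when it first enters a small neighborhood of $p'\cup S$. Inside that neighborhood, modify $Y_n$ so that it agrees with $Y$ near $p'\cup S$. The segment passes close to a fundamental domain of the stable set of $p'\cup S$. Unless $y$ lies in this stable set already, we apply Lemma \ref{l.connect} near $y$ and near that domain, in tubes that avoid $p'\cup S$ and the past of $y$. This puts $y$ in the stable set. Each strong unstable manifold of $S$ meets $W^s(p')$ transversely. So in both cases $y$ is a limit of transverse homoclinic points of $p'$.

There is therefore a periodic orbit $q$ that passes near $y$ and spends most of its time near $p'$. Its center exponent is $O(\chi)$, and one of its strong stable leaves crosses the band. Flip $q$, keeping the crossing. Now $q$ has index $i-1$ and $W^s(q)$ crosses the band.

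Finally, for each $s$, add an arbitrarily small drift along $S$, depending continuously on $s$, for which $p(s)$ is hyperbolic and attracts all of $S$. Then $p(s)$ is attached. By the intermediate value theorem, $W^u(p(s))$ meets $W^s(q)$ for some $s$. This contradicts Proposition \ref{p.index}.
\end{proof}

\subsection{A field with large unstable discs}

The device of sending the separatrices to a periodic orbit comes from \cite{BGY}.

\begin{Lemma}\label{l.prepare}
Given $\Theta>0$, there are a field $Y$ arbitrarily near $X_1$ and a compact invariant subset $\Gamma$ of $A=\overline{W^u(p,Y)}$ with the following properties.
\begin{enumerate}[(a)]
\item $\Gamma$ contains $p$ and all periodic orbits in $A$ of period at most $\Theta$. These are hyperbolic.
\item There is no strong connection between $\Gamma$ and $A$.
\item For small $r$, each $x\in W^u(p)$ at distance at least $r$ from $\Gamma$ is the center of a disc of radius $r/2$ in $W^u(p)\cap\Sigma_x$.
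\item If $Y_n\to Y$ are generic, the classes $C(p,Y_n)$ accumulate only on $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first put the unstable separatrices of the singularities of the class in $W^s(p)$, one at a time. Suppose that some of them are already \emph{settled} in this way for a field $Y$, and let $\gamma$ be another. Put a small ball on each settled separatrix, near its origin. For generic $Y_n\to Y$, the separatrix $\gamma$ accumulates on $p$, by (G5). Small perturbations of $Y_n$ in the balls restore the settled connections. They do not change $\gamma$ until it first enters a ball.

If $\gamma$ comes arbitrarily near $p$ before entering a ball, it approaches a point of $W^s(p)$ that lies on no settled separatrix. We apply Lemma \ref{l.connect} there.

Otherwise $\gamma$ first passes close to a point $z$ in a fundamental domain of $W^s(\si)$, where $\si$ is the origin of a settled separatrix. By (G5) and the inclination lemma, $z$ is a limit of points of $W^s(p)$ whose orbits follow that separatrix and then a fixed homoclinic orbit of $p$. Lemma \ref{l.connect}, applied just before $z$, connects $\gamma$ to one of them. This completes the induction.

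Consider the singularities of $C(p,X_1)$ and its periodic orbits of period at most $\Theta+1$. Let $\Gamma$ be the union of $p$, of their continuations, of the separatrices, and of one transverse connecting orbit from $p$ to each of these critical elements. Then (a) holds.

Strongly connected points of $\Gamma$ lie in the stable manifold of one critical element, and the flow saturations of the leaves of $\cF$ have codimension one there. So small perturbations along the finitely many connecting orbits remove all strong connections inside $\Gamma$. Let $\cW$ be the set of nearby fields for which the connections of the separatrices persist. It is locally closed, hence a Baire space. We take $Y$ generic in $\cW$.

\emph{Proof of (b).} Suppose that $y\in A\setminus\Gamma$ lies on $\cF(x)$ with $x\in\Gamma$. By (G3) both points are regular. The forward orbit of $y$ converges to $\Gamma$. Use Lemma \ref{l.connect}, in a thin tube ending just before $y$, to put $y$ in $W^u(p)$. The tube avoids $\Gamma$ and the future of $y$, so $\cF(x)$ is unchanged near $y$. Pushes in a tiny ball just before $y$ now give a family $y_v$ that crosses this leaf with degree one. By the inclination lemma, $x$ is a limit of points of $W^u(p)$ whose backward orbits stay arbitrarily near $\Gamma$. Such a point gives an unfolded connection, contrary to Lemma \ref{l.unfold}.

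\emph{Proof of (c).} Without singularities this follows from (E). Otherwise $\dim\cN^u=1$. Let $e$ be an endpoint of a maximal curve of $W^u(p)\cap\Sigma_x$, lying inside the chart. We show that $e$ is on a separatrix.

If it is not, a closed terminal arc of the curve meets no separatrix. So the whole arc can be carried backward through every passage near a singularity. By (E), its length outside these passages tends to zero. The points of the arc other than $e$ converge backward to $p$, hence so does $e$. Then $e\in W^u(p)$ and the curve extends, a contradiction.

\emph{Proof of (d).} Let $x\notin\Gamma$ be an accumulation point of the classes. For a basic open set $V\ni x$, the property that $W^u(p)$ meets $V$ is open. By genericity in $\cW$, it suffices to obtain it for fields in $\cW$ arbitrarily near $Y$.

For arbitrarily large $n$, some orbit of $W^u(p,Y_n)$ reaches $V$. Consider its part after the last visit to a small neighborhood of $p$. This part avoids small balls on the separatrices, because the orbits through them lead directly to that neighborhood. It also passes close to a fundamental domain of $W^u(p)$. Restore the connections in the balls, and use Lemma \ref{l.connect} to join $W^u(p)$ to this part.
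\end{proof}

\subsection{Selecting a pair that can be connected}

\begin{Lemma}\label{l.select}
If $\Theta$ is large and $Y$ is close to $X_1$, then $A$ has no strong connection.
\end{Lemma}

Proposition \ref{p.connection} follows from this lemma, Lemma \ref{l.prepare}(d) and the last assertion of Lemma \ref{l.cone}.

\begin{proof}
\emph{Constants.} Fix $\vep$ so that the $\vep$-perturbations of $Y$ lie in $\cU_2$. Let $T_0,\rho$ be given by Lemma \ref{l.connect}. Choose $T$, $f$ and $L$ as in Step 2 of Lemma \ref{l.pull}. On $\cN^{ss}$ use an adapted norm, which decreases at a definite rate along the flow. Put $N=\lceil 2000\rho\rceil$ and $K_0=2L^{2N}$. Then choose $K_1$ much larger than $K_0L^{2N}$, then a large integer $n_0$, and put $\Theta=(N+n_0+3)T$. These constants do not depend on $Y$.

Let $s$ be small and put $g=s/K_1$. Over $N+n_0$ steps all nonlinear errors at the scale $s$ are $o(s)$, hence $o(g)$, as $s\to0$.

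A \emph{close pair} consists of points $x,y\in W^u(p)$ with $y\in\Sigma_x$ and
\[|y^{ss}|=s,\qquad |y^c|\le g,\qquad y^u=0 .\]
By Lemmas \ref{l.prepare}(b) and \ref{l.cone}, two points of $A$ with approximately this relative position are at a distance from $\Gamma$ that is much larger than $s$. This has two consequences. First, by Lemma \ref{l.prepare}(c), points of $W^u(p)$ near such a pair can be slid by distances $O(s)$ along their unstable discs, which have slope $o(1)$. Second, by Lemma \ref{l.prepare}(a), no orbit returns to within $O(s)$ of the pair in time less than $\Theta$.

Suppose that $A$ has a strong connection. Iterate it forward, approximate both points by points of $W^u(p)$, and slide. This gives close pairs for every small $s$.

\emph{Age.} Define a continuous function $\tau$ on $W^u(p)\setminus p$ as follows. On the local unstable manifold, it is a multiple of the logarithm of an adapted distance to $p$. Further on, it increases along the flow at a rate given by a cutoff function, which vanishes near the singularities and is constant away from them. We normalize it so that it gains at least $1$ along any orbit that leaves a small chart and returns to it. By (E), and because we work far from $p$ at the scale $s$, the slides above change $\tau$ by $o(1)$.

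Let $t_*$ be the infimum of $\max(\tau(x),\tau(y))$ over all close pairs. It is finite. Fix a close pair $(x,y)$ for which this maximum is less than $t_*+1/10$, and work in the chart at $x$.

A \emph{mark} is a point $z\in W^u(p)\cap\Sigma_x$ such that $z^u=0$, $|z^c|\le10g$, and $z^{ss}$ is within $10K_0g$ of $0$ or of $y^{ss}$. These two possibilities are the two \emph{colors}. A mark is \emph{old} if $\tau\le t_*-1/2$. We claim:
\begin{equation}\label{e.old}
|z^c-w^c|>0.9g\quad\text{for old marks $z,w$ of different colors.}
\end{equation}
Otherwise, flowing for a time $O(K_0/K_1)$ and sliding by $o(s)$ would turn $z,w$ into a close pair. That would contradict the definition of $t_*$.

\emph{Selection.} For marks $a,b$ of different colors, let $Q(a,b)$ be the set of marks $z$ such that $|z^{ss}-b^{ss}|\le K_0g$ and $z^c$ is within $g/100$ of the interval between $a^c$ and $b^c$. We find a \emph{target} $a$ and a \emph{source} $b$, both with $\tau<t_*+1/10$, such that $|a^c-b^c|\le 2g$ and:
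\begin{enumerate}[(S1)]
\item no $z\in Q(a,b)$ has $\tau(z)\le\tau(a)-0.9$;
\item no old $z\in Q(a,b)$ has $|z^c-a^c|\le g/100$.
\end{enumerate}

If $Q(x,y)$ contains no old mark, take $(a,b)=(x,y)$. Otherwise let $w$ be an old mark in it. If $Q(w,x)$ contains no old mark, take $(a,b)=(w,x)$. Otherwise let $w'$ be an old mark in it. Then $w$ and $w'$ are old, have different colors, and satisfy $|w^c-w'^c|\le1.02g$.

Consider the marks that are near $w$ or near $w'$, meaning within $K_0g$ in the strong stable coordinate and within $0.3g$ in the center coordinate. Among them choose an old mark $a$ for which $\tau(a)$ is within $1/10$ of the infimum. By symmetry assume that $a$ is near $w$, and take $b=w'$.

Every mark in $Q(a,b)$ has the color of $w'$. It is either near $w'$, or has center coordinate within $0.9g$ of $w^c$. So (S1) follows from the choice of $a$ in the first case, and from \eqref{e.old} in the second. Property (S2) follows from \eqref{e.old}.

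\emph{Moving the source.} Divide the center segment from $b$ to $(b^{ss},a^c,0)$ into $N$ equal parts, with endpoints $b_0=b,\dots,b_N$. Put $z_j=f^j(b_j)$. Let $J_j$ be the norm of $\psi^*_{jT}$ on $\cN^c_x$. For $0\le j\le N$, let $\Delta_j$ be the tube of radius $gJ_j/1000$ at $z_j$.

There are no short returns, so these tubes are embedded and pairwise disjoint. They avoid $p$. By the choice of $K_1$, they also avoid the first $N+n_0+1$ steps of the forward orbit of $a$.

Suppose that an orbit of $W^u(p)$ passes through $\Delta_j$. Pull it back to $\Sigma_x$ and slide it to $\{z^u=0\}$. The result is a mark in $Q(a,b)$ with center coordinate within $g/100$ of $b_j^c$. Hence, by (S1), the backward orbit of $a$ avoids all the tubes. By (S2), the backward orbit of $b$ avoids $\Delta_N$.

Apply Lemma \ref{l.connect} successively in $\Delta_0,\dots,\Delta_{N-1}$. We get $z_N\in W^u(p)$, and the backward orbit of $z_N$ has not visited $\Delta_N$ before. The point $f^N(a)$ is still in $W^u(p)$. Its center and unstable coordinates differ from those of $z_N$ by $o(g)$.

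Now use $\Delta_N$ to translate $z_N$ by vectors $v\in\cN^c\oplus\cN^u$ with $|v|\le\vep'g$. Here $\vep'>0$ depends only on $\vep$, $L$ and $N$. This gives a continuous family $Y_v\in\cU_2$, with points $y_v=f(z_N+v)$ and $x_v=f^{N+1}(a)$ in $W^u(p)$.

The next $n_0$ steps near the orbit of $x_v$ are unperturbed. So, at the scale $s$, the leaf $\cF(x_v)$ has slope $O(100^{-n_0})+o(1)$ over $\cN^{ss}$. For large $n_0$ the resulting error is much smaller than $\vep'g/L$. Thus $y_v$ crosses this leaf with degree $\pm1$, which contradicts Lemma \ref{l.unfold}.
\end{proof}

\section{Contraction of the center: proof of Proposition \ref{p.contraction}}\label{s.contraction}

Suppose that $\cN^s$ is not uniformly contracted over $\hat C$. By (G1), for every $Y$ near $X$ the class $C(p_0,Y)$ carries a regular ergodic measure with non-negative center exponent. We shall find a smooth $Y$ for which this is false.

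We may assume that $\La_Y$ has no strong connection, and that \eqref{e.cone} holds on it with $\alpha=1$. Let $O\subset\La_Y$ be a periodic orbit with positive center exponent. The leaf through a point of $\La_Y$ near $O$ meets $W^u_{loc}(O)$, so the point itself lies on $W^u_{loc}(O)$. Thus $O$ is a repeller in $\La_Y$, and
\begin{equation}\label{e.repel}
W^u(O)\cap C(p_0,Y)=\emptyset .
\end{equation}

Fix $T$ for which the dominations have ratio at least $100$. Put $f=\phi_T$ and $J=\|\psi^*_T|_{\cN^c}\|$. For $X$, no measure on $\hat C$ has a positive center exponent. So, after multiplying the norm by a continuous function as in \eqref{e.sub}, we have
\begin{equation}\label{e.slow}
\log J\le 1/20\quad\text{on }\La_Y,\ \text{for all $Y$ near $X$.}
\end{equation}

Write $J_n(x)=J(f^{-1}x)\cdots J(f^{-n}x)$. Fix $\theta\in(0,1/2)$, much smaller than the rate at which $\cN^c$ is contracted over the singularities. Call $x$ a \emph{Pliss point} if $J_n(x)\ge e^{-\theta n}$ for all $n\ge0$. Pliss points lie outside a fixed neighborhood of the singularities. By domination each has a local unstable disc, contained in $\La_Y$. This disc is a graph of slope at most $1/10$ over a ball in $\cN^u$ of small uniform radius $\delta_1$.

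\subsection{A measure with a gap in its support}

\begin{Lemma}\label{l.gap}
Arbitrarily near $X$ there is a smooth field $Y$ with a non-periodic regular ergodic measure $\mu$ on $\La_Y$, of non-negative center exponent, whose support $K$ has the following property. There are a non-periodic regular point $x_0\in K$ and an orientation of $\cN^c_{x_0}$ such that
\begin{equation}\label{e.gap}
y^c\le\tfrac34|y^u|\qquad\text{for all }y\in K\cap\Sigma_{x_0}\text{ near }x_0 .
\end{equation}
\end{Lemma}

\begin{proof}
By (G4) and Pliss' lemma, the support of each $i$-neutral measure $\nu$ of $X$ contains a point $x_\nu$ that is a limit of Pliss points of periodic orbits with center exponents tending to zero. For each $k$, choose finitely many periodic orbits with center exponents in $(-1/k,0)$, such that every $x_\nu$ is within $\delta_1/100$ of one of their Pliss points. Flip these orbits. Then approximate the result by a smooth field $Y_k$ whose periodic orbits are hyperbolic. We have $Y_k\to X$.

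Let $\mu_k$ be a regular ergodic measure on $C(p_0,Y_k)$ with non-negative center exponent. By \eqref{e.repel} it is not periodic. Almost every ergodic component of a limit of the $\mu_k$ is $i$-neutral. So for some large $k$ the support $K$ of $\mu=\mu_k$ contains a point $w\in\Sigma_o$ with $|w|\le\delta_1/50$, where $o$ is a Pliss point of a flipped orbit.

Let $y^c=\gamma(y^u)$ describe the center coordinate of the unstable disc of $o$. By \eqref{e.cone} and \eqref{e.repel}, no point of $K$ in the chart satisfies this equation. Orient the center so that $w^c<\gamma(w^u)$. Maximize $y^c-\frac12|y^u-w^u|$ over the compact set of $y\in K$ with $|y|\le\delta_1/2$ and $y^c<\gamma(y^u)$. The slope bound and \eqref{e.cone} show that a maximizer $x_0$ has $|x_0|<\delta_1/2$. It therefore satisfies \eqref{e.gap}.

Suppose that $x_0$ lies on a periodic orbit $q$. The center exponent of $q$ is negative, by \eqref{e.repel}. Since $K$ is transitive and larger than $q$, it contains a point $x_1\notin q$ on the local unstable disc of $x_0$. This point also satisfies \eqref{e.gap}. Indeed, suppose that points arbitrarily near $x_1$ violate it. Under backward iteration their displacement from the orbit of $x_1$ grows and becomes tangent to the positive center direction, while that orbit converges to $q$. This gives violations at $x_0$. So we replace $x_0$ by $x_1$.
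\end{proof}

Fix $Y$, $\mu$, $K$ and $x_0$. From now on $C_1,C_2,\dots$ denote constants that may depend on $Y$. We lift $f$ and $\mu$ symmetrically to the double cover that orients $\cN^c$, and keep the notation.

\subsection{Distances to nearest neighbors}

For a small $\delta>0$ put
\[q(x)=\delta\inf_{n\ge0}e^{\theta n}J_n(x).\]
Then $q>0$ almost everywhere, and $q=\delta$ exactly at the Pliss points. Also
\begin{equation}\label{e.q}
q(fx)=\min\big(\delta,\ e^\theta J(x)q(x)\big).
\end{equation}

A \emph{neighbor of $x$ with lag $t\in\RR$} is a point $y=\phi_{tT}(x)\in\Sigma_x$ with $y^c>0$ and $|y^u|\le y^c$. For an interval $I\ni 0$, let $\omega_I(t)=\max(0,1-\operatorname{dist}(t,I))$. Define
\[h_I(x)=\min\Big(q(x),\ \inf\frac{y^c}{\omega_I(t)}\Big),\qquad
e_I=\log h_I\circ f-\log h_I-\log J,\]
where the infimum is over the neighbors of $x$. The function $h_I$ is positive almost everywhere. The \emph{defect} $e_I$ measures how much faster than the derivative the distance to the nearest neighbor grows. The weight $\omega_I$ absorbs the small changes of lag along the flow.

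Fix $N$, and let $I$ run over the intervals $I_j=[-j,N-j]$, $0\le j\le N$. For a family of functions $F=(F_I)$ put
\begin{equation}\label{e.mean}
\langle F\rangle=\sum_{j=0}^N\int F_{I_j}\,d\mu=\int\sum_{j=0}^N F_{I_j}(f^jx)\,d\mu(x).
\end{equation}
In the last sum, all the points $f^jx$ take their neighbors from the same orbit segment.

\begin{Lemma}\label{l.bounded}
If $\delta$ is small, then $\langle h+e^+\rangle$ is bounded independently of $N$.
\end{Lemma}

\begin{proof}
\emph{Step 1: negative defects.} Suppose that $h_I(fx)$ is realized by a neighbor $y$. By \eqref{e.cone}, $|y|=y^c$. Since $Y$ is smooth, the preimage of $y$ is a neighbor of $x$ with center coordinate $(1+O(y^c))y^c/J(x)$, and its lag differs by $O(y^c)$. Hence $e_I(x)\ge-C_1h_I(fx)$.

If $h_I(fx)=q(fx)<\delta$, then $e_I(x)\ge\theta$ by \eqref{e.q}. If $h_I(fx)=\delta$, then $e_I(x)\ge-1/20$ by \eqref{e.slow}.

A measurable coboundary that is bounded below is integrable and has integral zero. So $e_I$ is integrable, and $\int e_I\,d\mu=-\int\log J\,d\mu\le0$. With $D=\langle e^+\rangle<\infty$ we obtain
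\begin{equation}\label{e.balance}
D\le\langle e^-\rangle\le C_1\langle h\rangle+\tfrac1{20}\langle 1_{\{h=\delta\}}\rangle .
\end{equation}

Let $e^*_I=\sup_{n\ge1}\frac1n\sum_{k=1}^ne_I^+\circ f^{-k}$. The maximal ergodic inequality gives
\begin{equation}\label{e.max}
\langle 1_{\{e^*\ge t\}}\rangle\le D/t\qquad(t>0).
\end{equation}

\emph{Step 2: ordering the Pliss points.} Cover the set of Pliss points by finitely many balls, much smaller than $\delta_1$, each with a reference chart. For a typical $x$, consider the Pliss points $x_j=f^jx$, $0\le j\le N$, that lie in one ball. The unstable disc of $x_j$ meets the slice $\{y^u=0\}$ of the reference chart in a point $x_j^*$.

These points have distinct center coordinates. Otherwise two of them would coincide, by \eqref{e.cone}. The orbit of $x$ would then be backward asymptotic to a shift of itself, and $\mu$ would be periodic.

Let $\Delta_j$ be the center distance from $x_j^*$ to the next such point, in the direction given by the orientation at $x_j$. Put $\Delta_j=1$ if there is none. Summing over all the balls,
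\begin{equation}\label{e.sum}
\sum_j\Delta_j\le C_2 .
\end{equation}
We claim that, for $I=I_j$,
\begin{equation}\label{e.compare}
h_I(x_j)\le C_3\,\Delta_j^{\,1-2e^*_I(x_j)} .
\end{equation}

We may assume that $\Delta=\Delta_j$ is small. Let $x_l^*$ be the next point, and iterate $x_j,x_j^*,x_l^*,x_l$ backward $n=\lceil\log(1/\Delta)\rceil$ times. After $k$ steps the distances along the unstable discs are $O(50^{-k}/J_k(x_j))$.

The vector from $x_j^*$ to $x_l^*$ stays in a fixed cone about $\cN^c$, by domination and \eqref{e.cone}. At each step its center coordinate is divided by $J$. The relative error is bounded by a constant times the distance of the pair from the orbit of $x_j$. Since $J_k(x_j)\ge e^{-\theta k}$, induction shows that these errors are $O(25^{-k}+\Delta e^{\theta k})$. Their sum over $k\le n$ is bounded.

So after $n$ steps that center coordinate is comparable to $\Delta/J_n(x_j)$, and the distances along the discs are negligible beside it. The orbit of $x_l$ therefore gives a neighbor of $f^{-n}x_j$. Its lag is within $1/2$ of $I$, because the balls are small. Hence
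\[h_I(f^{-n}x_j)\le C_3\Delta/J_n(x_j).\]
Adding the $n$ defects between $f^{-n}x_j$ and $x_j$ proves \eqref{e.compare}. The constants $C_1,C_2,C_3$ do not depend on $\delta$ or $N$.

\emph{Step 3: absorption.} By \eqref{e.compare}, at a Pliss point either $h\le3C_3\Delta_j$ or $e^*\ge1/(4\log(1/h))$, provided $\delta$ is small. Group the points of the second kind by the dyadic size of $h\le\delta$. Then \eqref{e.max} and \eqref{e.sum} give
\[\langle h\,1_{\rm Pliss}\rangle\le C_4+C_4\,\delta\log(1/\delta)\,D .\]

If $x$ is not a Pliss point, let $f^{-n}x$ be the last Pliss point before it. Then $J_n(x)<e^{-\theta n}$. So either $e^*_I(x)\ge\theta/2$, or $h_I(x)\le e^{-\theta n/2}h_I(f^{-n}x)$. Using \eqref{e.max} in the first case and summing over $n$ in the second, we get
\begin{equation}\label{e.h}
\langle h\rangle\le C_5+C_5\,\delta\log(1/\delta)\,D .
\end{equation}

A point with $h=\delta$ is a Pliss point. By \eqref{e.compare} it has $\Delta_j\ge(\delta/C_3)^2$ or $e^*\ge1/4$. Therefore
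\[\langle1_{\{h=\delta\}}\rangle\le C_2(C_3/\delta)^2+4D .\]

Choose $\delta$ with $C_1C_5\,\delta\log(1/\delta)\le1/4$, and insert the last two bounds in \eqref{e.balance}. The coefficient of $D$ on the right is at most $1/4+1/5$. So $D$ is bounded independently of $N$, and by \eqref{e.h} so is $\langle h\rangle$.
\end{proof}

\subsection{End of the proof}

We first show that
\begin{equation}\label{e.summable}
\sum_{n\ge1}J_n(x_0)^{-1}<\infty .
\end{equation}

Fix a large $m$. Let $B$ be a tube of length $T$ at $x_0$, oriented as in \eqref{e.gap}. Since $x_0$ is not periodic, we can take $B$ so thin that it has very small measure and any $m$ consecutive iterates of a point meet it at most twice.

By \eqref{e.gap} and \eqref{e.cone}, the function $y^c-\frac78|y^u|$ has a strict maximum at $x_0$ among the points of $K$ in a fixed ball of $\Sigma_{x_0}$. Maximize it over the crossings of that ball by the segment $\phi_{[-2T,(N+2)T]}(x)$. For large $N$ and most $x$, the maximizer lies in $B$ and is not near an end of the segment. It has no neighbor on the segment within a fixed distance, because the function increases along the positive center cone.

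So there is $\gamma>0$, independent of $m$, with the following property. Call $(z,I)$ \emph{isolated} if $z\in B$ and $h_I(z)\ge\min(\gamma,q(z))$. Then $\langle 1_{\rm isolated}\rangle\ge1/4$ for large $N$, by \eqref{e.mean}. On the other hand, by invariance and the choice of $B$,
\[\Big\langle 1_{\rm isolated}\cdot\sum_{n=1}^m(h+e^+)\circ f^{-n}\Big\rangle\le2\langle h+e^+\rangle .\]
By Lemma \ref{l.bounded}, there is an isolated $(z,I)$ with
\[\sum_{n=1}^m(h_I+e_I^+)(f^{-n}z)\le C_6,\]
where $C_6$ does not depend on $m$. In particular,
\begin{equation}\label{e.back}
h_I(f^{-n}z)\ge e^{-C_6}h_I(z)/J_n(z)\qquad(1\le n\le m).
\end{equation}

The number $h_I(z)$ is bounded below independently of $m$. This is clear unless $h_I(z)=q(z)$. In that case let $f^{-n'}z$ be the last Pliss point up to $z$. For $n\le\min(n',m)$, equation \eqref{e.q} gives $q(f^{-n}z)=e^{-\theta n}q(z)/J_n(z)$. Comparing with \eqref{e.back} gives $\theta n\le C_6$. So for large $m$ we have $n'\le C_6/\theta$, and $q(z)$ is bounded below.

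Summing \eqref{e.back} now bounds $\sum_{n\le m}J_n(z)^{-1}$ independently of $m$. Let $m\to\infty$ and shrink $B$. The points $z$ accumulate on the orbit of $x_0$, and \eqref{e.summable} follows.

We finish with the classical argument of Denjoy and Schwartz. By domination and \eqref{e.cone}, one backward step multiplies the distance $r$ between the orbit of $x_0$ and a nearby point of $K$ by at most $(1+O(r))/J$. By \eqref{e.summable} and induction, every $y\in K\cap\Sigma_{x_0}$ close to $x_0$ is, after $n$ backward steps, within $2|y|/J_n(x_0)$ of $f^{-n}x_0$. These distances are summable. So all such points are backward asymptotic to the orbit of $x_0$, with small shifts of time.

A $\mu$-typical orbit crosses this neighborhood infinitely often. It is therefore backward asymptotic to a non-trivial shift of itself, and its $\alpha$-limit set consists of periodic or singular points. It is also backward recurrent, so it is periodic. This contradicts Lemma \ref{l.gap} and proves Proposition \ref{p.contraction}. \qed

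\begin{thebibliography}{ABCDW}\small

\bibitem[ABC]{ABC} F. Abdenur, C. Bonatti, S. Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, \emph{Israel J. Math.} 183 (2011).

\bibitem[ABCDW]{ABCDW} F. Abdenur, C. Bonatti, S. Crovisier, L. J. D\'iaz, L. Wen, Periodic points and homoclinic classes, \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem[Ar]{Ar} A. Arbieto, Sectional Lyapunov exponents, \emph{Proc. Amer. Math. Soc.} 138 (2010).

\bibitem[ABMR]{ABMR} A. Arbieto, W. Britto, C. A. Morales, E. Rego, Robust transitivity without sectional-hyperbolicity, arXiv:2603.16476.

\bibitem[ARH]{ARH} A. Arroyo, F. Rodriguez Hertz, Homoclinic bifurcations and uniform hyperbolicity for three-dimensional flows, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).

\bibitem[BC1]{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).

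\bibitem[BC2]{BC2} C. Bonatti, S. Crovisier, Center manifolds for partially hyperbolic sets without strong unstable connections, \emph{J. Inst. Math. Jussieu} 15 (2016).

\bibitem[BdL]{BdL} C. Bonatti, A. da Luz, Star flows and multisingular hyperbolicity, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[BD]{BD} C. Bonatti, L. J. D\'iaz, Robust heterodimensional cycles and $C^1$-generic dynamics, \emph{J. Inst. Math. Jussieu} 7 (2008).

\bibitem[BGY]{BGY} C. Bonatti, S. Gan, D. Yang, Dominated chain recurrent class with singularities, arXiv:1106.3905.

\bibitem[Cr]{Cr} S. Crovisier, Partial hyperbolicity far from homoclinic bifurcations, \emph{Adv. Math.} 226 (2011).

\bibitem[CLYZ]{CLYZ} S. Crovisier, A. da Luz, D. Yang, J. Zhang, On the notions of singular domination and (multi-)singular hyperbolicity, arXiv:2003.07099.

\bibitem[CP]{CP} S. Crovisier, E. Pujals, Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms, \emph{Invent. Math.} 201 (2015).

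\bibitem[CY1]{CY1} S. Crovisier, D. Yang, Homoclinic tangencies and singular hyperbolicity for three-dimensional vector fields, arXiv:1702.05994.

\bibitem[CY2]{CY2} S. Crovisier, D. Yang, Robust transitivity of singular hyperbolic attractors, \emph{Math. Z.} 298 (2021).

\bibitem[CY3]{CY3} S. Crovisier, D. Yang, Topologically stable manifolds for index-1 singular dominated splittings, arXiv:2505.06942.

\bibitem[GY]{GY} S. Gan, D. Yang, Morse--Smale systems and horseshoes for three dimensional singular flows, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[GYZ]{GYZ} S. Gan, J. Yang, R. Zheng, Lyapunov stable chain recurrence classes for singular flows, arXiv:2202.09742.

\bibitem[Go]{Go} N. Gourmelon, A Franks' lemma that preserves invariant manifolds, \emph{Ergodic Theory Dynam. Systems} 36 (2016).

\bibitem[Ha]{Ha} S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, \emph{Ann. of Math.} 145 (1997).

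\bibitem[LGW]{LGW} M. Li, S. Gan, L. Wen, Robustly transitive singular sets via approach of an extended linear Poincar\'e flow, \emph{Discrete Contin. Dyn. Syst.} 13 (2005).

\bibitem[LYYZ]{LYYZ} M. Li, F. Yang, J. Yang, R. Zheng, An example derived from Lorenz attractor, arXiv:2302.02098.

\bibitem[Ma]{Ma} R. Ma\~n\'e, Hyperbolicity, sinks and measure in one dimensional dynamics, \emph{Comm. Math. Phys.} 100 (1985).

\bibitem[MP]{MP} C. A. Morales, M. J. Pacifico, Lyapunov stability of $\omega$-limit sets, \emph{Discrete Contin. Dyn. Syst.} 8 (2002).

\bibitem[MPP]{MPP} C. A. Morales, M. J. Pacifico, E. Pujals, Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers, \emph{Ann. of Math.} 160 (2004).

\bibitem[PYY]{PYY} M. J. Pacifico, F. Yang, J. Yang, Entropy theory for sectional hyperbolic flows, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021).

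\bibitem[Pa]{Pa} J. Palis, A global perspective for non-conservative dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005).

\bibitem[Po]{Po} R. Potrie, Generic bi-Lyapunov stable homoclinic classes, \emph{Nonlinearity} 23 (2010).

\bibitem[PS]{PS} E. Pujals, M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, \emph{Ann. of Math.} 151 (2000).

\bibitem[SGW]{SGW} Y. Shi, S. Gan, L. Wen, On the singular-hyperbolicity of star flows, \emph{J. Mod. Dyn.} 8 (2014).

\bibitem[W1]{W96} L. Wen, On the $C^1$ stability conjecture for flows, \emph{J. Differential Equations} 129 (1996).

\bibitem[W2]{W02a} L. Wen, A uniform $C^1$ connecting lemma, \emph{Discrete Contin. Dyn. Syst.} 8 (2002).

\bibitem[W3]{W02b} L. Wen, Homoclinic tangencies and dominated splittings, \emph{Nonlinearity} 15 (2002).

\bibitem[W4]{W04} L. Wen, Generic diffeomorphisms away from homoclinic tangencies and heterodimensional cycles, \emph{Bull. Braz. Math. Soc.} 35 (2004).

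\bibitem[WX]{WX} L. Wen, Z. Xia, $C^1$ connecting lemmas, \emph{Trans. Amer. Math. Soc.} 352 (2000).

\bibitem[YY]{YY} F. Yang, J. Yang, Aperiodic classes, Newhouse phenomenon and the strong Palis conjecture (research announcement), arXiv:2612.26711.

\end{thebibliography}
\end{document}
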